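\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ques}{Question}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sc}{\mathcal S}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\Pol}{\mathcal P}
\newcommand{\Hc}{\mathcal H}
\newcommand{\G}{\mathfrak G}
\newcommand{\bl}{\boldsymbol\ell}
\newcommand{\brho}{\boldsymbol\rho}
\newcommand{\btau}{\boldsymbol\tau}
\newcommand{\br}{\mathbf r}
\newcommand{\bM}{\mathbf M}
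\newcommand{\ep}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Sym}{Sym}

\title[Commuting flows from the Lieb--Liniger model]{Commuting flows for infinitely many bosons\\ from the Lieb--Liniger model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mendelson, Nahmod, Pavlovi\'c, Rosenzweig and Staffilani constructed Poisson commuting energies for the one-dimensional cubic Gross--Pitaevskii (GP) hierarchy, and asked for a rigorous connection between these energies, their flows, and the Lieb--Liniger model. We supply this connection. For every $n$, the mean field limit of the unitary group generated by the $n$-th Lieb--Liniger charge is the $n$-th GP flow. This holds for both signs of the coupling, for all times, and for every sequence of initial states whose marginals converge, with no assumption on regularity or energy. We also obtain the energies as limits of the charges. Along the way we strengthen the involution theorem: the flows extend to all admissible hierarchies and commute there, and every equation of the nonlinear Schr\"odinger hierarchy is globally well-posed in $L^2(\R)$.
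\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Main discussion}
The Lieb--Liniger (LL) model \cite{LL} describes $N$ bosons on the line with a contact interaction. In the mean field scaling its Hamiltonian is
\begin{equation}\label{eq:LL}
H_N=-\sum_{j=1}^N\partial_{x_j}^2+2c\sum_{j<k}\delta(x_j-x_k),\qquad c=\kappa\hbar,\quad \hbar=\frac1{N-1},\quad\kappa\in\{\pm1\}.
\end{equation}
Its generalized eigenfunctions are labelled by rapidities $\lambda_1,\dots,\lambda_N$. The power sums $Q_n=\sum_j\lambda_j^{n-1}$, called the \emph{charges}, are commuting self-adjoint operators, and $Q_3=H_N$. As $N\to\infty$, the dynamics of $H_N$ is described by the Gross--Pitaevskii (GP) hierarchy, whose factorized solutions are given by the nonlinear Schr\"odinger equation (NLS)
\[
i\partial_t\phi+\partial_x^2\phi=2\kappa|\phi|^2\phi .
\]
The NLS has Poisson commuting integrals $I_n$. The Hamiltonian equation of $I_n$ is called the $n$-th NLS.

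Mendelson, Nahmod, Pavlovi\'c, Rosenzweig and Staffilani \cite{MNPRS} found the corresponding structure for infinitely many particles. They defined linear functionals $\Hc_n$ on hierarchies with Schwartz kernels, and their involution theorem states that $\{\Hc_n,\Hc_m\}=0$. They also proved that the Hamiltonian equation of $\Hc_n$, the $n$-th GP hierarchy, has factorized solutions governed by the $n$-th NLS. Following a thesis of Calogero, they conjectured that this integrability is inherited from the LL model, and they left open the problem of making the connection rigorous (see also \cite{Th}). Two questions thus remain.

\begin{ques}\label{q1}
Does the involution theorem integrate to commuting global flows on all hierarchies which arise as limits of $N$-particle states, whatever their regularity?
\end{ques}

\begin{ques}\label{q2}
Are these flows the mean field limits of the groups $e^{-itQ_n}$, and are the $\Hc_n$ the limits of $Q_n/N$?
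\end{ques}

We answer both questions affirmatively. Apart from the trivial cases $n=1,2$, the dynamical part of Question \ref{q2} has, to our knowledge, been treated only for $n=3$. In that case Ammari and Breteaux \cite{AB} proved convergence for data in $H^2$. Rosenzweig \cite{Ro} obtained a rate, and covered $L^2$ data when the $N$-particle state is truncated in frequency. In the physics literature, the limit from the LL model to the NLS has been studied through the thermodynamic Bethe ansatz, see for example \cite{DV}.

Question \ref{q1} amounts to well-posedness of the NLS hierarchy in $L^2$. For $n=3,4$ this is known, even in $H^s$ with $s>-1/2$ \cite{HKV}. For odd $n\ge5$, Adams \cite{Ad} proved global well-posedness in $H^s$ with $s\ge(n-3)/4$. Klaus, Koch and Liu \cite{KKL} treated the KdV hierarchy in $H^{-1}$ and the Gardner hierarchy in $L^2$.

The usual mean field methods start from an expression of the Hamiltonian as a sum of few-body operators. For the higher charges, the formal expressions of this kind contain ill-defined products of delta functions \cite{Da}. We never use such an expression, and we never differentiate the quantum flows in time. Instead we show that $e^{-itQ_n}$ solves an operator-valued factorization problem exactly, with bounds independent of $N$. The limiting problem has only one solution, and that solution is the classical flow.

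\section{Statement of main results and blueprint of proofs}
\subsection{Review of known results}\label{ssec:rev}
For $\phi\in\Sc(\R)$, put
\begin{equation}\label{eq:wn}
w_1=\phi,\qquad w_{n+1}=-i\partial_xw_n+\kappa\bar\phi\sum_{k=1}^{n-1}w_kw_{n-k},\qquad I_n(\phi)=\int_\R\bar\phi\,w_n\,dx\in\R .
\end{equation}
The $n$-th NLS is $\partial_t\phi=-i\,\delta I_n/\delta\bar\phi$. It conserves the $L^2$ norm, since $I_n$ is phase invariant. Let $\G_\infty^*$ be the space of sequences $\Gamma=(\gamma^{(k)})_{k\in\N}$ of self-adjoint bosonic operators with Schwartz kernels, and write $\Gamma_\phi=(\proj{\phi^{\otimes k}})_{k\in\N}$. By \cite{MNPRS}, $\Hc_n$ is a continuous linear functional on $\G_\infty^*$ with $\Hc_n(\Gamma_\phi)=I_n(\phi)$, and $\Gamma_{\phi(t)}$ solves the $n$-th GP hierarchy when $\phi(t)$ is a Schwartz solution of the $n$-th NLS.

Besides the Wick calculus, we rely on four known facts. Below, $\sigma_3=\diag(1,-1)$, $\sigma_+=e_1e_2^t$ and $\sigma_-=e_2e_1^t$. Inner products are linear in the second entry.

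\smallskip\noindent\textbf{(F1) Schwartz solutions} \cite{BC,Zhou}. For both signs of $\kappa$, the $n$-th NLS is globally well-posed in $\Sc(\R)$.

\smallskip\noindent\textbf{(F2) Zero curvature} \cite[Part I, Chapter III]{FT}. Let
\begin{equation}\label{eq:U}
U(x,z)=-\tfrac{iz}2\sigma_3+\kappa\bar\phi(x)\sigma_++\phi(x)\sigma_- .
\end{equation}
There is a traceless matrix $V_n$, polynomial in $z$ and in $\phi,\bar\phi$ and their derivatives, and equal to $\frac i2z^{n-1}\sigma_3$ when $\phi=0$, such that solutions of the $n$-th NLS satisfy $\partial_tU-\partial_xV_n+[U,V_n]=0$.

\smallskip\noindent\textbf{(F3) The Bethe transform} \cite{Ox,HO}, see also \cite{PS}. Let $\F_\nu=L^2_{\rm sym}(\R^\nu)$. Let $\beta_\lambda$ be the symmetric function given for $x_1<\dots<x_\nu$ by
\begin{equation}\label{eq:bethe}
\beta_\lambda(x)=\sum_{\sigma\in\mathbb S_\nu}\prod_{j<k}\Big(1+\frac{ic}{\lambda_{\sigma j}-\lambda_{\sigma k}}\Big)e^{i\sum_j\lambda_{\sigma j}x_j}.
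\end{equation}
For $c>0$, let $\Lambda_\nu$ be the set of unordered real $\nu$-tuples. For $c<0$, let it be the set of unordered $\nu$-tuples which are unions of strings $\{\xi+\frac{ic}2(l+1-2j)\}_{j=1}^l$ with $\xi\in\R$, $l\in\N$. There is a measure on $\Lambda_\nu$ such that, almost everywhere, the $\lambda_j$ are distinct and $\beta_\lambda$ is bounded, and such that $\Psi\mapsto\ip{\beta_\lambda}\Psi$ extends from $L^1\cap\F_\nu$ to a unitary map $\F_\nu\to L^2(\Lambda_\nu)$. It turns the LL Hamiltonian into multiplication by $\sum_j\lambda_j^2$.

For an entire function $g$, let $Q[g]$ be the operator corresponding to multiplication by $\sum_jg(\lambda_j)$, so that $Q_n=Q[\lambda^{n-1}]$. Each $\lambda\in\Lambda_\nu$ is invariant under conjugation. Hence $Q[g]$ is self-adjoint if $g$ is real on $\R$.

\smallskip\noindent\textbf{(F4) The quantum de Finetti theorem} \cite{AN,LNR}. Let $\B$ be the closed unit ball of $L^2(\R)$ with the weak topology, a compact metrizable space. Let
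\[
\mathfrak S=\Big\{\Gamma_\mu=\int_\B\Gamma_\phi\,d\mu(\phi):\ \mu\text{ a probability measure on }\B\Big\},
\]
with the topology of weak-$*$ convergence of each component in the trace class. If $\gamma_N$ is a density matrix on $\F_N$ and each marginal $\gamma_N^{(k)}$ has a weak-$*$ limit $\gamma^{(k)}$, then $(\gamma^{(k)})_k\in\mathfrak S$. The admissible hierarchies of density matrices are the $\Gamma_\mu$ with $\mu$ carried by the unit sphere.

\subsection{Statement of main results}
Let $\Pol_d$ be the space of real polynomials of degree at most $d$, where $d$ is arbitrary. For $h(\lambda)=\sum_nt_n\lambda^{n-1}\in\Pol_d$, let $S_h:\Sc(\R)\to\Sc(\R)$ be the composition, in order of increasing $n$, of the time $t_n$ maps of the $n$-th NLS. Our first result answers Question \ref{q1}.

\begin{thm}[Global involution theorem]\label{thm:flow}
The map $(h,\phi)\mapsto S_h\phi$ extends to a continuous map $\Pol_d\times L^2(\R)\to L^2(\R)$. It is also continuous for the weak topology on bounded sets, and
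\[
\|S_h\phi\|_{L^2}=\|\phi\|_{L^2},\qquad S_hS_{h'}=S_{h+h'} .
\]
The formula $\mathbf S_h\Gamma_\mu=\int\Gamma_{S_h\phi}\,d\mu(\phi)$ defines a continuous action of $\Pol_d$ on $\mathfrak S$ by affine maps.
\end{thm}

Convex combinations of the $\Gamma_\phi$ with $\phi\in\Sc\cap\B$ are dense in $\mathfrak S$. So $\mathbf S_{t\lambda^{n-1}}$ is the only continuous affine flow which agrees with the factorized solutions of the $n$-th GP hierarchy. We call it the \emph{$n$-th GP flow}. The involution theorem of \cite{MNPRS} is the infinitesimal form of the commutativity of these flows.

Our main result shows that this commutativity is the limit of the commutativity of the LL charges.

\begin{thm}[Mean field limit of all the flows]\label{thm:main}
Let $\kappa\in\{\pm1\}$. Let $\gamma_N$ be any density matrices on $\F_N$ whose marginals converge weak-$*$ to $\Gamma=(\gamma^{(k)})_{k\in\N}$. Then for every $k$, locally uniformly in $h\in\Pol_d$,
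\begin{equation}\label{eq:main}
\big(e^{-iQ[h]}\gamma_Ne^{iQ[h]}\big)^{(k)}\longrightarrow(\mathbf S_h\Gamma)^{(k)}\qquad\text{weak-$*$ as }N\to\infty .
\end{equation}
If $\Tr\gamma^{(1)}=1$, the convergence is in trace norm.
\end{thm}

For example, let $\phi$ be any unit vector in $L^2(\R)$, and let $\Psi_N$ be any wave functions whose marginals tend to $\Gamma_\phi$. Then the marginals of $e^{-itQ_n}\Psi_N$ tend to $\Gamma_{\phi(t)}$ in trace norm, where $\phi(t)$ is the solution of the $n$-th NLS with datum $\phi$. The last theorem completes the answer to Question \ref{q2}.

\begin{thm}[Mean field limit of the charges]\label{thm:energy}
Let $n\in\N$ and $\kappa\in\{\pm1\}$.
\begin{enumerate}[(a)]
\item If the marginals of $\gamma_N$ converge in trace norm to $\Gamma\in\G_\infty^*$, then
\[
\Hc_n(\Gamma)=\lim_{K\to\infty}\lim_{N\to\infty}\frac1N\Tr\big(\gamma_N\,Q[\lambda^{n-1}e^{-\lambda^2/K^2}]\big).
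\]
\item If $\phi\in\Sc(\R)$ and $\|\phi\|_{L^2}=1$, then the spectral measure of $Q_n/N$ in the state $\phi^{\otimes N}$ converges weakly to the point mass at $\Hc_n(\Gamma_\phi)=I_n(\phi)$.
\end{enumerate}
\end{thm}

\begin{remark}
Some cutoff is needed in (a), because one very fast particle can dominate $Q_n$ without affecting $\Gamma$. We do not obtain a rate in Theorem \ref{thm:main}. Nor do we address uniqueness for the $n$-th GP hierarchy among all solutions with values in $\G_\infty^*$.
\end{remark}

We now outline the proofs. Let $m(z;\phi)$ be the matrix of Jost solutions of \eqref{eq:U} at a fixed point $x$, and put
\[
E_h(z)=\diag(1,e^{-ih(z)}).
\]
For large $|\Im z|$, the matrix $m$ is close to the identity, uniformly in $\phi\in\B$. By (F2), $m(z;S_h\phi)E_h(z)m(z;\phi)^{-1}$ extends to an entire function of finite order. By Liouville's theorem, this property characterizes $S_h\phi$. Our key result, Proposition \ref{prop:key}, is that the Wick quantization of $m$ has the same property with respect to $e^{-iQ[h]}$, once the spectral parameter of one column is shifted by $ic$. The Phragm\'en--Lindel\"of principle then gives bounds near the real axis, where the Wick series cannot be controlled. Finally, we let $N\to\infty$ in a $C^*$-algebra and apply Liouville's theorem there.

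Several ingredients come from earlier work. The characterization of classical flows by factorization goes back to Sato and to Segal and Wilson \cite{SW}. Its version with Weyl functions and entire transfer matrices is developed in \cite{Ko,KKZ}, and Zhang \cite{Zh} compares time transfer matrices to prove uniqueness for the defocusing NLS hierarchy with almost periodic data. Wick-ordered transition matrices, their exchange relations and the eigenvalue formula of Lemma \ref{lem:eig} belong to the quantum inverse scattering method \cite{Sk,CTW,Gu}. We prove the versions that we need. Quantum time components of Lax pairs are built from the $R$-matrix, at an algebraic level, in \cite{DF}. The formulation of a mean field limit as an Egorov theorem in operator norm follows \cite{FKP}.

\subsection{Organization of the paper}
Section \ref{sec:pre} contains preliminaries. In Section \ref{sec:con} we prove Proposition \ref{prop:key}. Theorems \ref{thm:flow}, \ref{thm:main} and \ref{thm:energy} are proved in Sections \ref{sec:flow}, \ref{sec:main} and \ref{sec:energy}, respectively.

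\section{Preliminaries}\label{sec:pre}
Throughout, $N\ge2$, so that $|c|\le1$. We write
\[
\Omega=\{|\Im z|>100\},\qquad\Sigma=\{|\Im z|\le200\},\qquad\ep_z=\operatorname{sgn}\Im z,
\]
and $y$ denotes the modulus of the imaginary part of the spectral parameter. We use several sectors $\F_\nu$ with the same $\hbar$ and $c$. A sector is \emph{low} if $\nu\hbar\le2$. The sector $\F_N$ is low, and in a low sector all rapidities satisfy $|\Im\lambda_j|\le1$.

\subsection{Wick quantization}
A \emph{monomial} of degree $p+q$ is a function $b(\phi)=\ip{\phi^{\otimes p}}{K\phi^{\otimes q}}$, where the \emph{kernel} $K:L^2(\R^q)\to L^2(\R^p)$ is bounded. Its Wick quantization vanishes on $\F_\nu$ for $\nu<q$, and otherwise
\[
\Op(b)|_{\F_\nu}=\hbar^{\frac{p+q}2}\frac{\sqrt{\nu!\,\nu'!}}{(\nu-q)!}\,\Sym_{\nu'}(K\otimes1):\F_\nu\to\F_{\nu'},\qquad\nu'=\nu+p-q .
\]
Between low sectors, its norm is at most $2^{(p+q)/2}\|K\|$. If $p=q=k\le N$, then
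\begin{equation}\label{eq:trace}
\Tr(\gamma_N\Op(b))=\frac{\hbar^kN!}{(N-k)!}\Tr(K\gamma_N^{(k)}).
\end{equation}
We quantize a series of monomials with fixed $p-q$ and increasing degrees term by term. Only finitely many terms act on a given sector.

Wick's theorem \cite[Section 2]{AN} says that $\Op(b)\Op(b')=\Op(b\star b')$. Here $b\star b'$ is the sum over all ways of contracting factors $\phi(s)$ of $b$ with factors $\bar\phi(s')$ of $b'$, each contracted pair being replaced by $\hbar\delta(s-s')$. In particular, for monomials and on low sectors,
\begin{equation}\label{eq:wick}
\Op(b)\Op(b')=\Op(bb')+O(\hbar).
\end{equation}
There is no error if $b$ and $b'$ depend on the restrictions of $\phi$ to disjoint intervals.

\subsection{Frames}
Let $\mathfrak A$ be a unital $C^*$-algebra.

\begin{mydef}
A \emph{frame} over $\mathfrak A$ is a holomorphic map $M:\Omega\to GL_2(\mathfrak A)$ such that $M$ and $M^{-1}$ are bounded and $M(iy)\to1$ as $y\to+\infty$. For frames $M,M'$, we write $M\xrightarrow hM'$ if $M'E_hM^{-1}$ and its inverse extend from $\Omega$ to entire functions of finite order.
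\end{mydef}

\begin{lemma}[Rigidity]\label{lem:rigid}\leavevmode
\begin{enumerate}[(i)]
\item If $M\xrightarrow hM'\xrightarrow{h'}M''$, then $M\xrightarrow{h+h'}M''$. If $M\xrightarrow hM'$ and $D$ is a diagonal frame, then $MD\xrightarrow hM'D$.
\item If $M\xrightarrow hM'$ and $M\xrightarrow hM''$, then $M'=M''$.
\item Let $\Phi$ be a Banach space valued function, holomorphic near $\Sigma$ and of finite order on $\Sigma$. If $\|\Phi(z)\|\le C_0e^{C_0|z|^d}$ on $\partial\Sigma$, then $\|\Phi(z)\|\le C(C_0,d)\,e^{|z|^{2d+2}}$ on $\Sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) holds because $E_{h'}E_h=E_{h+h'}$ and $E_h$ commutes with $D$. In (ii), the function $M''M'^{-1}=(M''E_hM^{-1})(M'E_hM^{-1})^{-1}$ extends to an entire function of finite order which is bounded on $\Omega$. By the Phragm\'en--Lindel\"of principle it is bounded on $\Sigma$. So it is constant, and its value at $i\infty$ is $1$. For (iii), note that $\Re z^{2d+2}\ge\frac12|z|^{2d+2}-C$ on $\Sigma$, and apply the same principle to $e^{-z^{2d+2}}\Phi(z)$.
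\end{proof}

\subsection{Jost solutions}
Let $T(x,x';z)$ solve $\partial_xT=U(x,z)T$ with $T(x',x';z)=1$. For $z\notin\R$ and $x\ge x'$, put
\[
\tau(x,x';z)=e^{i\ep_zz(x-x')/2}\,T(x,x';z).
\]
Let $(e_z,e_z')=(e_1,e_2)$ if $\ep_z=1$, and $(e_z,e_z')=(e_2,e_1)$ if $\ep_z=-1$.

The Dyson series of $\tau$ is a sum over paths $[x',x]\to\{e_1,e_2\}$. A jump from $e_1$ to $e_2$ at $s$ has weight $\phi(s)$, and the reverse jump has weight $\kappa\bar\phi(s)$. A stay in $e_z$ has weight $1$. A stay of length $t$ in $e_z'$ has weight $e^{i\ep_zzt}$, of modulus $e^{-yt}$. Define a column $\ell$, a row $\rho$, a column $r$ and a scalar $a$ by
\[
\ell(x,z)=\tau(x,-\infty;z)e_z,\qquad\rho(x,z)=e_z^t\,\tau(\infty,x;z),\qquad r=(-\rho_2,\rho_1)^t,\qquad a(z)=\rho\ell .
\]
Thus $a(z)=e_z^t\,\tau(\infty,-\infty;z)e_z$ does not depend on $x$. We denote the Wick quantizations by $\btau,\bl,\brho,\br$ and $A$. The entries of $\bl(x,z)$ commute with those of $\brho(x,w)$, and $A=\brho\bl$.

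\begin{lemma}\label{lem:jost}
In each entry of $\tau,\ell,\rho,a$, the part of degree $k$ is a monomial whose kernel has norm at most $y^{-k/2}$. On each sector, we have the strong limits
\begin{align*}
\btau(x,x';z)e_z&\to\bl(x,z),&\btau(x,x';z)e_z'&\to0\ \text{ if }\ep_z=-1&&(x'\to-\infty),\\
e_z^t\btau(x',x;z)&\to\brho(x,z),&(e_z')^t\btau(x',x;z)&\to0\ \text{ if }\ep_z=+1&&(x'\to+\infty).
\end{align*}
\end{lemma}
\begin{proof}
Drop the ordering constraints between different stays in $e_z'$. The kernel is then dominated pointwise by a tensor product with one factor for each such stay. A stay between two jumps links one $\phi$ to one $\bar\phi$, and gives a convolution operator of norm $1/y$. A stay between a jump and an endpoint gives a vector or a linear functional of norm at most $y^{-1/2}$. This proves the bound.

The two limits on the left remove a spatial cutoff from a bounded kernel. In the two limits on the right, the constant term tends to zero. In every other term, the jump nearest to $x'$ has weight $\phi$. So the dominating kernel has as a factor the linear functional given by $e^{-y|s-x'|}$, which tends to zero strongly.
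\end{proof}

Suppressing $x$, we define for $z\in\Omega$ the matrices with columns
\begin{equation}\label{eq:M}
m(z;\phi)=\begin{cases}(\ell(z),\,r(z)),&\ep_z=1,\\(-r(z),\,\ell(z)),&\ep_z=-1,\end{cases}\qquad
\bM(z)=\begin{cases}(\bl(z),\,\br(z+ic)),&\ep_z=1,\\(-\br(z+ic),\,\bl(z)),&\ep_z=-1.\end{cases}
\end{equation}
The matrix $\bM(z)$ acts on $\F_\nu\oplus\F_{\nu-1}$. Diagonal entries contain only even degrees, and off-diagonal entries only odd degrees. Put $\chi_{x,y}(s)=e^{-y(x-s)}1_{s<x}$. For $\|\phi\|_{L^2}^2\le2$ and on low sectors, Lemma \ref{lem:jost} gives
\begin{gather}
\|m-1\|,\ \|\bM-1\|\le2y^{-1/2}\le\tfrac15,\qquad |m_{jj}-1|,\ \|\bM_{jj}-1\|,\ |a-1|,\ \|A-1\|\le3/y,\label{eq:Mbd}\\
m_{21}(iy;\phi)=\ip{\chi_{x,y}}\phi+O(y^{-3/2}),\qquad\bM_{21}(iy)=\Op(\ip{\chi_{x,y}}\cdot)+O(y^{-3/2}).\label{eq:M21}
\end{gather}
These bounds are uniform in $x$ and $N$. We will recover the field from \eqref{eq:M21} by means of the next lemma.

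\begin{lemma}\label{lem:rec}
Let $\Delta$ be a bounded antilinear map from $L^2(\R)$ to a Banach space. If $\|\Delta(\chi_{x,y})\|\le Cy^{-3/2}$ for all $x$ and all large $y$, then $\Delta=0$.
\end{lemma}
\begin{proof}
For $f\in C_c(\R)$, the Bochner integral $f_y=y\int f(x)\chi_{x,y}\,dx$ tends to $f$ in $L^2$ as $y\to\infty$, while $\|\Delta(f_y)\|\le C\|f\|_{L^1}y^{-1/2}$.
\end{proof}

\section{The construction: an entire evolution matrix for the LL model}\label{sec:con}
In this section we fix $N$, a point $x$, and a low sector $\F_\nu$ with $\nu\ge1$. Let $\hat z$ be the spectral parameter of the second column of $\bM(z)$. That is, $\hat z=z+ic$ if $\ep_z=1$, and $\hat z=z$ if $\ep_z=-1$.

\begin{prop}\label{prop:key}
For $h\in\Pol_d$, the function
\[
\mathbb U_h(z)=\bM(z)\,e^{-iQ[h]}E_h(\hat z)\,\bM(z)^{-1},\qquad z\in\Omega,
\]
extends to an entire function with values in the bounded operators on $\F_\nu\oplus\F_{\nu-1}$. It satisfies $\|\mathbb U_h(z)\|\le Ce^{C|z|^{2d+2}}$, where $C$ depends only on $d$ and on a bound for the coefficients of $h$.
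\end{prop}

\subsection{Step 1: The charges as functions of $A$}
Put
\[
\alpha(w,\lambda)=1+\frac{i\ep_wc}{w-\lambda}.
\]

\begin{lemma}\label{lem:eig}
For $w\in\Omega$, the Bethe transform turns $A(w)$ into multiplication by $\prod_j\alpha(w,\lambda_j)$.
\end{lemma}
\begin{proof}
Let $\ep_w=1$ and $-\infty=x_0<x_1<\dots<x_\nu$. By the path expansion,
\[
(A(w)\Psi)(x_1,\dots,x_\nu)=\sum_{k\ge0}c^k\sum_{0=j_0<j_1<\dots<j_k\le\nu}\int\prod_{l=1}^ke^{iw(x_{j_l}-s_l)}\,\Psi(x')\,ds ,
\]
where $s_l$ ranges over $(x_{j_{l-1}},x_{j_l})$, and $x'$ is obtained by replacing each $x_{j_l}$ with $s_l$ and sorting. The exponential equals $e^{iw\sum_j(x_j-x_j')}$. Each sorted coordinate is of one of three types. It is \emph{fixed} if $x_j'=x_j$, \emph{shifted} if $x_j'=x_{j-1}$, and \emph{free} if it is integrated over $(x_{j-1},x_j)$ with weight $c$. Every sequence of types occurs exactly once, subject to the rule that a shifted coordinate is not first and does not follow a fixed one.

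Insert $\Psi(x')=e^{i\sum_j\lambda_jx_j'}$ and put $u_j=ic/(w-\lambda_j)$. A free integration gives $u_j$ times the value at $x_j'=x_j$, minus $u_j$ times the value at $x_j'=x_{j-1}$. The second term vanishes for $j=1$, since $\Im w>\Im\lambda_1$. We obtain a sum over words beginning with $\mathsf R$, in the letters $\mathsf R$ (for $x_j'=x_j$) and $\mathsf L$ (for $x_j'=x_{j-1}$). A pair $\mathsf{RL}$ at positions $j,j+1$ has weight
\[
(1+u_j)(1-u_{j+1})-1=\frac{u_ju_{j+1}}{ic}(\lambda_j-\lambda_{j+1}-ic).
\]
Every other $\mathsf R$ has weight $1+u_j$, and every other $\mathsf L$ has weight $1-u_j$.

Now sum over permutations as in \eqref{eq:bethe}. Suppose that a word has $\mathsf{RL}$ at $j,j+1$. The product of the displayed weight with $1+ic/(\lambda_j-\lambda_{j+1})$ is odd under $\lambda_j\leftrightarrow\lambda_{j+1}$. The product of all remaining factors is even, because $x_j'=x_{j+1}'$. So this word contributes zero. Only $\mathsf{RR}\cdots\mathsf R$ survives, and $A(w)\beta_\lambda=\prod_j\alpha(w,\lambda_j)\beta_\lambda$.

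The same formula follows for $\ep_w=-1$, since the reflection $x\mapsto-x$ exchanges $A(w)$ with $A(-w)$ and $\beta_\lambda$ with $\beta_{-\lambda}$. Finally, $A(w)$ is bounded on $L^1$ and on $L^\infty$, and $\overline{a(w)}=a(\bar w)$. Hence $\ip{\beta_\lambda}{A(w)\Psi}=\ip{A(\bar w)\beta_\lambda}\Psi$ for $\Psi\in L^1\cap\F_\nu$. The lemma follows because $\lambda$ is invariant under conjugation.
\end{proof}

Let $\mathcal G$ be the real span of the functions $\lambda^ke^{-\delta\lambda^2}$ with $k\ge0$ and $\delta>0$. For $Y\ge300$, let $C_Y$ be the positively oriented boundary of the strip $\{|\Im w|\le Y\}$. For $G\in\mathcal G$, and for a function $X$ within distance $1/2$ of the identity, put
\[
\mathcal C_G[X]=\frac1{2\pi i}\int_{C_Y}G(w)\,\frac{\log X(w-i\ep_wc/2)}{i\ep_wc}\,dw,\qquad G_c(\lambda)=\int_{-1/2}^{1/2}G(\lambda+ics)\,ds .
\]
We have
\[
\frac{\log\alpha(w-i\ep_wc/2,\lambda)}{i\ep_wc}=\int_{-1/2}^{1/2}\frac{ds}{w-\lambda-ics}.
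\]
Cauchy's formula and Lemma \ref{lem:eig} therefore give
\begin{equation}\label{eq:cauchy}
\mathcal C_G[\alpha(\cdot,\lambda)]=G_c(\lambda)\quad\text{for }|\Im\lambda|\le250,\qquad\mathcal C_G[A]=Q[G_c].
\end{equation}

\subsection{Step 2: Exchange relations}
For $w,z\notin\R$, write $\eta=w-z$ and
\[
\theta(w,z)=\begin{cases}\eta-ic,&\ep_w=\ep_z,\\ \eta,&\ep_w=-1,\ \ep_z=1,\\(\eta^2+c^2)/\eta,&\ep_w=1,\ \ep_z=-1.\end{cases}
\]

\begin{lemma}\label{lem:exch}
For $j,k\in\{1,2\}$,
\begin{align}
\eta\,\bl_j(w)\bl_k(z)-ic\,\bl_k(w)\bl_j(z)&=\theta(w,z)\,\bl_k(z)\bl_j(w),\label{eq:ll}\\
\eta\,\brho_k(z)\brho_j(w)-ic\,\brho_j(z)\brho_k(w)&=\theta(w,z)\,\brho_j(w)\brho_k(z).\label{eq:rr}
\end{align}
The second identity also holds with $\br$ in place of $\brho$.
\end{lemma}
\begin{proof}
Superscripts will indicate the factors of $\C^2\otimes\C^2$. Let $P$ be the flip and $R(\eta)=\eta-icP$. On a bounded interval, apply Wick's theorem to two Dyson series and sort all the integration variables. A contraction becomes a simultaneous jump of the two paths. It follows that $T^{(1)}(w)\star T^{(2)}(z)$ and $T^{(2)}(z)\star T^{(1)}(w)$ are the Dyson series of
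\[
U^{(1)}(w)+U^{(2)}(z)+c\,\sigma_-\otimes\sigma_+\qquad\text{and}\qquad U^{(1)}(w)+U^{(2)}(z)+c\,\sigma_+\otimes\sigma_- ,
\]
respectively. We claim that $R(\eta)$ intertwines these generators. The terms containing $\phi$ or $\bar\phi$ commute with $P$. The remaining terms of the two generators act by the same scalar on $e_1\otimes e_1$, and likewise on $e_2\otimes e_2$. On the span of $e_1\otimes e_2$ and $e_2\otimes e_1$, the claim is the identity
\[
\begin{pmatrix}\eta&-ic\\-ic&\eta\end{pmatrix}\begin{pmatrix}-i\eta/2&0\\c&i\eta/2\end{pmatrix}
=\begin{pmatrix}-i\eta/2&c\\0&i\eta/2\end{pmatrix}\begin{pmatrix}\eta&-ic\\-ic&\eta\end{pmatrix}.
\]
We obtain Sklyanin's relation
\begin{equation}\label{eq:RTT}
R(\eta)\,\btau^{(1)}(w)\btau^{(2)}(z)=\btau^{(2)}(z)\btau^{(1)}(w)\,R(\eta).
\end{equation}

Apply \eqref{eq:RTT} to $e_w\otimes e_z$ and send the left endpoint to $-\infty$. By Lemma \ref{lem:jost}, all factors stay bounded on each sector. If $\ep_w=\ep_z$, then $R(\eta)$ acts on $e_w\otimes e_z$ by $\eta-ic$, and \eqref{eq:ll} follows. If $\ep_w=-1$ and $\ep_z=1$, then
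\[
R(\eta)(e_w\otimes e_z)=\eta\,e_w\otimes e_z-ic\,e_w'\otimes e_z'.
\]
The second term disappears in the limit, since the operator acting first is $\btau(w)e_w'$, which tends to zero strongly. This again gives \eqref{eq:ll}.

For \eqref{eq:rr} in these two cases, multiply \eqref{eq:RTT} on the left by $(e_w\otimes e_z)^t$ and send the right endpoint to $+\infty$. In the extra term, the operator acting first is now $(e_z')^t\btau(z)$ with $\ep_z=1$, which tends to zero strongly.

The case $\ep_w=1$, $\ep_z=-1$ follows by exchanging $w$ and $z$ and using $R(\eta)R(-\eta)=-(\eta^2+c^2)$. The last assertion follows from $\br=(-\brho_2,\brho_1)^t$.
\end{proof}

We now form a matrix whose dependence on $z$ is explicit:
\[
\mathbb B(w,z)=\eta\,A(w)\,1-ic\,\bl(w)\brho(w),\qquad
\mathbb A(w,z)=\begin{cases}\mathbb B(w,z)/(\eta-ic),&\ep_w=1,\\ \mathbb B(w,z)/\eta,&\ep_w=-1.\end{cases}
\]
Here $\bl\brho$ is a column times a row. The point of the next lemma is that the same matrix $\mathbb A$ is diagonalized by $\bM(z)$ in both half-planes.

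\begin{lemma}\label{lem:inter}
For $w,z\in\Omega$ with $|w-z|>1$,
\[
\mathbb A(w,z)\,\bM(z)=\bM(z)\,\diag\big(A(w),\ \alpha(w,\hat z)A(w)\big).
\]
\end{lemma}
\begin{proof}
By \eqref{eq:ll}, and because $\brho$ commutes with $\bl$,
\[
(\mathbb B\,\bl(z))_k=\sum_j\brho_j(w)\big[\eta\,\bl_j(w)\bl_k(z)-ic\,\bl_k(w)\bl_j(z)\big]=\theta(w,z)\,\bl_k(z)A(w).
\]
Put $\tilde{\bl}=(-\bl_2,\bl_1)$. At the parameter $w$, we have $A=\sum_j\tilde{\bl}_j\br_j$ and $A\delta_{kj}-\bl_k\brho_j=\br_k\tilde{\bl}_j$. With $\zeta=z+ic$, this gives
\[
(\mathbb B\,\br(\zeta))_k=\sum_j\tilde{\bl}_j(w)\big[(w-\zeta)\,\br_j(w)\br_k(\zeta)+ic\,\br_k(w)\br_j(\zeta)\big]=-\theta(\zeta,w)\,\br_k(\zeta)A(w).
\]
In the last step we used \eqref{eq:rr} for the pair $(\zeta,w)$. Thus $\mathbb B\bM=\bM\diag(b_1A,b_2A)$, with the following scalars:
\[
\begin{array}{c|cccc}
(\ep_w,\ep_z)&(+,+)&(+,-)&(-,+)&(-,-)\\ \hline
b_1&\eta-ic&\eta-ic&\eta&\eta\\
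b_2&\eta&(\eta^2+c^2)/\eta&\eta(\eta-2ic)/(\eta-ic)&\eta-ic
\end{array}
\]
In each case $\mathbb A=\mathbb B/b_1$ and $b_2/b_1=\alpha(w,\hat z)$.
\end{proof}

\subsection{Step 3: Continuation across the real axis}
\begin{proof}[Proof of Proposition \ref{prop:key}]
Take $Y=300$. The difference $\mathbb A(w,z)-A(w)1$ equals $\frac{ic}{\eta-ic}(A1-\bl\brho)$ or $-\frac{ic}\eta\bl\brho$. Hence $\|\mathbb A(w,z)-1\|\le1/2$ for $|\Im w|\ge299$ and $|\Im z|\le201$. For $G\in\mathcal G$, the function
\[
\Phi_G(z)=\exp\big(-i\,\mathcal C_G[\mathbb A(\cdot,z)]\big)
\]
is therefore holomorphic and bounded near $\Sigma$, although this bound depends on $N$ and $G$. By Lemma \ref{lem:inter} and \eqref{eq:cauchy},
\begin{equation}\label{eq:PhiG}
\Phi_G(z)=\bM(z)\,e^{-iQ[G_c]}\diag(1,e^{-iG_c(\hat z)})\,\bM(z)^{-1},\qquad z\in\Sigma\cap\Omega .
\end{equation}

The map $g\mapsto g_c$ is unipotent on $\Pol_d$, with inverse bounded uniformly for $|c|\le1$. Choose $g\in\Pol_d$ with $g_c=h$, and take $G=ge^{-\delta\lambda^2}$ with $0<\delta\le1$. Then $|G_c(\hat z)|\le C(1+|z|^d)$ on $\partial\Sigma$, and $e^{-iQ[G_c]}$ is unitary. So \eqref{eq:PhiG} and \eqref{eq:Mbd} give $\|\Phi_G(z)\|\le Ce^{C|z|^d}$ on $\partial\Sigma$, with $C$ independent of $\delta,N,\nu$ and $x$. By Lemma \ref{lem:rigid}(iii), $\|\Phi_G(z)\|\le Ce^{|z|^{2d+2}}$ on all of $\Sigma$, with the same uniformity.

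Let $\delta\to0$. Then $G_c\to h$ pointwise, so $e^{-iQ[G_c]}\to e^{-iQ[h]}$ strongly by dominated convergence. Hence $\Phi_G(z)\to\mathbb U_h(z)$ strongly on $\Sigma\cap\Omega$. By Vitali's theorem, applied to matrix elements, $\Phi_G$ converges weakly throughout the interior of $\Sigma$ to a holomorphic function with the same bound. This is the required extension. Outside $\Sigma$, the bound follows from \eqref{eq:Mbd}.
\end{proof}

\section{The involution: commuting flows on $L^2$}\label{sec:flow}
The frame $m$ is not weakly continuous in $\phi$, because it detects mass escaping to spatial infinity. We show first that a diagonal factor accounts for this. Let $\diag m$ be the diagonal part of $m$, and put $\check m=m\,(\diag m)^{-1}$.

\begin{lemma}\label{lem:weyl}
For each $x$, the matrix $\check m$ is a frame over $C(\B)$.
\end{lemma}
\begin{proof}
By \eqref{eq:Mbd} and Cauchy's estimates, only continuity in $\phi$ needs proof. Consider the column $\ell$ with $\ep_z=1$, and let $\tau=\tau(x,x-L;z)$. Its kernels are bounded functions on bounded sets, hence compact operators. So its entries belong to $C(\B)$. Since $\ell(x)=\tau\,\ell(x-L)$ and $\det\tau=e^{izL}$,
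\begin{equation}\label{eq:loc}
\tau_{11}\ell_2(x)-\tau_{21}\ell_1(x)=e^{izL}\ell_2(x-L).
\end{equation}
Both $\tau_{11}$ and $\ell_1$ are within $1/2$ of $1$. Thus $\tau_{21}/\tau_{11}\to\ell_2(x)/\ell_1(x)$ uniformly on $\B$ as $L\to\infty$. For $\ep_z=-1$, exchange the indices and use $\det\tau=e^{-izL}$. For the column $r$, argue in the same way with $r(x)=\operatorname{adj}(\tau(x+L,x;z))\,r(x+L)$.
\end{proof}

\begin{lemma}\label{lem:class}
If $\phi\in\Sc\cap\B$, then $m(\cdot\,;\phi)\xrightarrow hm(\cdot\,;S_h\phi)$ over $\C$, for every $x$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:rigid}(i), we may assume that $h=t\lambda^{n-1}$. Along the flow, (F2) gives
\[
\partial_t\tau(x,x')=V_n(x)\tau(x,x')-\tau(x,x')V_n(x').
\]
Since $\tau$ is bounded and $V_n\to\frac i2z^{n-1}\sigma_3$ at $\pm\infty$, we get
\[
\partial_t\ell=(V_n-\tfrac i2\ep_zz^{n-1})\ell,\qquad\partial_t\rho=\rho(\tfrac i2\ep_zz^{n-1}-V_n).
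\]
As $V_n$ is traceless, the second equation is equivalent to $\partial_tr=(V_n+\frac i2\ep_zz^{n-1})r$. Hence $\partial_tm=V_nm-\frac i2z^{n-1}m\sigma_3$ in both half-planes. It follows that $m(z;S_h\phi)E_h(z)m(z;\phi)^{-1}$ is the solution of
\[
\partial_t\Phi=(V_n-\tfrac i2z^{n-1})\Phi,\qquad\Phi|_{t=0}=1 .
\]
The coefficients are polynomial in $z$, so $\Phi^{\pm1}$ are entire of finite order.
\end{proof}

\begin{prop}\label{prop:ext}
The map $(h,\phi)\mapsto S_h\phi$ extends continuously to $\Pol_d\times\B\to\B$. For each $h$ and $x$, there is a frame $\check m_h$ over $C(\B)$ such that $\check m\xrightarrow h\check m_h$ and, uniformly in $x$ and $\phi$,
\begin{equation}\label{eq:mh}
(\check m_h)_{21}(iy;\phi)=\ip{\chi_{x,y}}{S_h\phi}+O(y^{-3/2}).
\end{equation}
\end{prop}
\begin{proof}
For $\phi\in\Sc\cap\B$, define $\check m_h(z;\phi)=m(z;S_h\phi)\,(\diag m(z;\phi))^{-1}$. By \eqref{eq:Mbd} and \eqref{eq:M21}, we have \eqref{eq:mh} and $\check m_h^{\pm1}=1+O(y^{-1/2})$, with absolute constants. By Lemmas \ref{lem:class} and \ref{lem:rigid}(iii), the functions $(\check m_hE_h\check m^{-1})^{\pm1}$ are entire and bounded by $Ce^{C|z|^{2d+2}}$, uniformly in $\phi$ and locally uniformly in $h$.

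Let $(h_k,\phi_k)\to(h,\phi)$ in $\Pol_d\times\B$, with $\phi_k\in\Sc$. By Montel's theorem and Lemma \ref{lem:weyl}, the sequence $\check m_{h_k}(\cdot\,;\phi_k)$ is precompact, and each limit point $M'$ is a frame over $\C$ with $\check m(\cdot\,;\phi)\xrightarrow hM'$. By Lemma \ref{lem:rigid}(ii), the sequence converges to a limit depending only on $(h,\phi)$. So $\check m_h$ extends continuously to $\Pol_d\times\B$. By Vitali's theorem, so do the two entire functions above, and they keep their bounds. This gives $\check m\xrightarrow h\check m_h$ over $C(\B)$.

Any weak limit point of $S_{h_k}\phi_k$ satisfies \eqref{eq:mh} in place of $S_h\phi$, for all $x$. By Lemma \ref{lem:rec}, at most one element of $\B$ does so. Hence $S_{h_k}\phi_k$ converges weakly to a limit depending only on $(h,\phi)$, which defines the continuous extension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
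For $\phi\in\Sc\cap\B$, Lemmas \ref{lem:class} and \ref{lem:rigid} show that $S_hS_{h'}\phi$ and $S_{h+h'}\phi$ have the same frame at every $x$. They are therefore equal, by \eqref{eq:M21} and Lemma \ref{lem:rec}. The group law extends to $\B$ by continuity.

Approximating $\phi$ in norm by Schwartz functions gives $\|S_h\phi\|_{L^2}\le\|\phi\|_{L^2}$. The same inequality for $S_{-h}$ gives equality. Weak continuity and conservation of the norm imply norm continuity. The argument applies to the ball of any radius $R\ge1$, once the numbers $100$ and $200$ defining $\Omega$ and $\Sigma$ are multiplied by $R^2$.

By the Stone--Weierstrass theorem and averaging over the phase, every phase invariant $F\in C(\B)$ is a uniform limit of finite sums
\begin{equation}\label{eq:poly}
P(\phi)=\sum_{l\ge0}\ip{\phi^{\otimes l}}{K_l\phi^{\otimes l}},\qquad K_l\text{ of finite rank}.
\end{equation}
So $\int F\,d\mu$ is a continuous function of $\Gamma_\mu$. Constant $h$ gives the phase rotations, and $S_h$ commutes with these. We may therefore take $F(\phi)=\ip{(S_h\phi)^{\otimes k}}{K(S_h\phi)^{\otimes k}}$ with $K$ compact. This element of $C(\B)$ depends continuously on $h$. It follows that $\mathbf S_h$ is well defined and jointly continuous.
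\end{proof}

\section{The equations of motion: $Q_n$ and the $n$-th GP flow}\label{sec:main}
\subsection{The limit algebra}
Fix a free ultrafilter $\omega$ on $\N$. Let $\mathcal K_j$ be the Hilbert space ultraproduct of the spaces $\F_{N+j}$, and put $\mathcal K=\bigoplus_{j\in\Z}\mathcal K_j$. For fixed $j$, the sector $\F_{N+j}$ is low when $N$ is large. A sequence of operators $X_N$ which change the particle number by a fixed amount induces an operator $[X]$ on $\mathcal K$, with
\[
\|[X]\|=\sup_j\lim_{N\to\omega}\|X_N|_{\F_{N+j}}\| ,
\]
whenever this is finite. The construction respects sums, products and adjoints. By Cauchy's estimates, it takes locally uniformly bounded holomorphic families to holomorphic families. Let $\mathfrak A$ be the algebra of bounded operators on $\mathcal K$.

Put $\psi(f)=[\Op(\ip f\cdot)]$ for $f\in L^2(\R)$. By \eqref{eq:wick}, these operators generate a commutative unital $C^*$-algebra. Since $\hbar(N+j)\to1$, we have $\|\psi(f)\|\le\|f\|_{L^2}$. So every character of this algebra has the form $\psi(f)\mapsto\ip f\phi$ with $\phi\in\B$. Gelfand's theorem gives a unital $*$-homomorphism
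\[
\pi:C(\B)\to\mathfrak A,\qquad\pi(\ip f\cdot)=\psi(f).
\]
By \eqref{eq:wick} and finite rank approximation,
\begin{equation}\label{eq:compact}
[\Op(b)]=\pi(b)\quad\text{for every monomial $b$ with compact kernel.}
\end{equation}
The kernels of $m$ are not all compact. The next lemma replaces \eqref{eq:compact} for them.

\begin{lemma}\label{lem:MD}
We have $[\bM]=\pi(\check m)D$, where $D=\diag[\bM]$ is a diagonal frame over $\mathfrak A$ and $D=1+O(1/y)$.
\end{lemma}
\begin{proof}
The assertions about $D$ follow from \eqref{eq:Mbd}. The shift in \eqref{eq:M} disappears in the limit, since $c\to0$. Let $\ep_z=1$ and $\tau=\tau(x,x-L;z)$. The factors in $\ell(x)=\tau\,\ell(x-L)$ depend on disjoint intervals, so this identity survives quantization. By \eqref{eq:compact} and Lemma \ref{lem:jost}, $[\btau]=\pi(\tau)$. As in \eqref{eq:loc}, we obtain
\[
\pi(\tau_{11})[\bl_2(x)]-\pi(\tau_{21})[\bl_1(x)]=e^{izL}[\bl_2(x-L)].
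\]
Multiply by $\pi(1/\tau_{11})$ and let $L\to\infty$. This gives $[\bl_2]=\pi(\ell_2/\ell_1)[\bl_1]$. The other columns are treated as in Lemma \ref{lem:weyl}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $h_N\to h$ in $\Pol_d$, and consider the unitary operator $\mathcal U=[e^{-iQ[h_N]}]$.

\begin{prop}[Egorov theorem]\label{prop:egorov}
For every $F\in C(\B)$, we have $\mathcal U^*\pi(F)\,\mathcal U=\pi(F\circ S_h)$.
\end{prop}
\begin{proof}
Fix $x$. By Proposition \ref{prop:key}, the function $e^{iQ[h_N]}\mathbb U_{h_N}(z)$ and its inverse $\mathbb U_{-h_N}(z)e^{-iQ[h_N]}$ are entire and bounded by $Ce^{C|z|^{2d+2}}$, uniformly in $N$ and in the low sector. They induce entire functions of finite order with values in $M_2(\mathfrak A)$. On $\Omega$, the first of these equals $(\mathcal U^*[\bM]\,\mathcal U)E_h[\bM]^{-1}$. Hence
\[
[\bM]\xrightarrow h\mathcal U^*[\bM]\,\mathcal U .
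\]
On the other hand, Lemma \ref{lem:MD}, Proposition \ref{prop:ext} and Lemma \ref{lem:rigid}(i) give
\[
[\bM]=\pi(\check m)D\xrightarrow h\pi(\check m_h)D .
\]
By Lemma \ref{lem:rigid}(ii), $\mathcal U^*[\bM]\,\mathcal U=\pi(\check m_h)D$. Take the $(2,1)$ entry at $z=iy$. By \eqref{eq:M21}, \eqref{eq:mh} and $D=1+O(1/y)$,
\[
\mathcal U^*\psi(\chi_{x,y})\,\mathcal U=\pi\big(\ip{\chi_{x,y}}{S_h\,\cdot\,}\big)+O(y^{-3/2}),
\]
uniformly in $x$. Lemma \ref{lem:rec} now gives the proposition for $F=\ip f\cdot$. These functions generate the unital $C^*$-algebra $C(\B)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By (F4), $\Gamma=\Gamma_\mu$ for some $\mu$. Let $K$ be a compact operator on $\F_k$, and put $b(\phi)=\ip{\phi^{\otimes k}}{K\phi^{\otimes k}}$. Given $\varepsilon>0$, choose $P$ as in \eqref{eq:poly} with $\sup_\B|b\circ S_h-P|\le\varepsilon$. Proposition \ref{prop:egorov} and \eqref{eq:compact} give
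\[
\lim_{N\to\omega}\big\|e^{iQ[h_N]}\Op(b)e^{-iQ[h_N]}-\Op(P)\big\|_{\F_N\to\F_N}\le\varepsilon .
\]
Take the trace against $\gamma_N$. By \eqref{eq:trace}, $\Tr(\gamma_N\Op(P))\to\int P\,d\mu$. Using \eqref{eq:trace} again and letting $\varepsilon\to0$, we find that
\[
\lim_{N\to\omega}\Tr\Big(K\big(e^{-iQ[h_N]}\gamma_Ne^{iQ[h_N]}\big)^{(k)}\Big)=\int b\circ S_h\,d\mu=\Tr\big(K(\mathbf S_h\Gamma)^{(k)}\big).
\]
Since $\omega$ is arbitrary, this is an ordinary limit.

If $\Tr\gamma^{(1)}=1$, then $\mu$ is carried by the unit sphere, so $(\mathbf S_h\Gamma)^{(k)}$ has trace one. Weak-$*$ convergence of density matrices to a density matrix implies convergence in trace norm. Local uniformity in $h$ follows because the sequence $h_N\to h$ was arbitrary and $\mathbf S_h\Gamma$ is continuous in $h$.
\end{proof}

\section{The correspondence: $Q_n$ and $\Hc_n$}\label{sec:energy}
\subsection{Expansion of $\log a$}
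For $\|\phi\|_{L^2}^2\le2$, $z\in\Omega$ and $G\in\mathcal G$, put
\[
p(z;\phi)=\frac{\log a(z;\phi)}{i\ep_z\kappa}=O(1/y),\qquad I_G(\phi)=\frac1{2\pi i}\int_{C_Y}G(z)p(z;\phi)\,dz .
\]
We need the classical trace expansion \cite{FT} with control of the remainder. In this section $K\ge300$ is a number and $G^K=G(\cdot/K)$. We write $P(\phi)$ for a polynomial in finitely many Schwartz seminorms of $\phi$, which may change from line to line.

\begin{lemma}\label{lem:asym}
For $G\in\mathcal G$, $q\in\N$ and $\phi\in\Sc$ with $\|\phi\|_{L^2}^2\le2$,
\[
\Big|I_{G^K}(\phi)-\sum_{j=1}^q\frac{G^{(j-1)}(0)}{(j-1)!}K^{1-j}I_j(\phi)\Big|\le P(\phi)K^{-q}.
\]
\end{lemma}
\begin{proof}
Take $Y=K$, so that $\int_{C_Y}|G^K|\,|dz|=O(K)$. By Cauchy's formula, it suffices to prove that
\begin{equation}\label{eq:asym}
\Big|p(z;\phi)-\sum_{j=1}^qI_j(\phi)z^{-j}\Big|\le P(\phi)y^{-q-1}.
\end{equation}
Since $p(\bar z)=\overline{p(z)}$, we may assume that $\ep_z=1$. The function $u=\ell_2/\ell_1$ satisfies
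\[
|u|\le1,\qquad\partial_xu=izu+\phi-\kappa\bar\phi u^2,\qquad p=-i\int\bar\phi u\,dx .
\]
By \eqref{eq:wn}, the function $u_q=i\sum_{j\le q}w_jz^{-j}$ solves the same equation up to an error bounded by $P(\phi)y^{-q}$.

Suppose that $y$ exceeds a suitable $P(\phi)$, so that $|u_q|\le1$ and $|\phi|\le y/4$. Then $u-u_q$ is a bounded solution of a linear equation with that error as source. Its coefficient $iz-\kappa\bar\phi(u+u_q)$ has real part at most $-y/2$. Hence $|u-u_q|\le P(\phi)y^{-q-1}$, and \eqref{eq:asym} follows. For the remaining values of $y$, \eqref{eq:asym} holds after enlarging $P$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:energy}}
On $\{|\Im\lambda|\le1\}$ we have $(G^K)_c-G^K=O(c^2K^{-2})$. So \eqref{eq:cauchy} gives, in operator norm on $\F_N$,
\begin{equation}\label{eq:QG}
\hbar\,Q[G^K]=\frac1{2\pi i}\int_{C_K}G^K(w)\,\frac{\log A(w-i\ep_wc/2)}{i\ep_w\kappa}\,dw+O(N^{-2}K^{-2}).
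\end{equation}

\begin{proof}[Proof of (a)]
Write $\Gamma=\Gamma_\mu$. The operator $\log A(w)$ is a series of products of quantized monomials, which converges in norm uniformly in $N$. By \eqref{eq:wick}, \eqref{eq:trace} and the trace norm convergence of the marginals,
\[
\Tr(\gamma_N\log A(w))\to\int\log a(w;\phi)\,d\mu(\phi).
\]
By Cauchy's estimates, the shift of $w$ in \eqref{eq:QG} does not affect this limit. Hence $N^{-1}\Tr(\gamma_NQ[G^K])\to\int I_{G^K}\,d\mu$.

Let $\mathcal O=1+x^2-\partial_x^2$. Since $\Gamma\in\G_\infty^*$, for all $s,k\in\N$ we have
\[
\int\ip\phi{\mathcal O^s\phi}^k\,d\mu=\Tr\big((\mathcal O^s)^{\otimes k}\gamma^{(k)}\big)<\infty .
\]
Thus $\mu$ is carried by $\Sc$, and every $P(\phi)$ is integrable. In particular, $\Hc_n(\Gamma)=\int I_n\,d\mu$. For $G=\lambda^{n-1}e^{-\lambda^2}$, Lemma \ref{lem:asym} with $q=n$ gives
\begin{equation}\label{eq:In}
K^{n-1}I_{G^K}(\phi)=I_n(\phi)+O(P(\phi)/K).
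\end{equation}
Integrate against $\mu$ and let $K\to\infty$.
\end{proof}

\begin{proof}[Proof of (b)]
Let $\mathbb P$ and $\mathbb E$ refer to the law of the rapidities in the state $\phi^{\otimes N}$. Put $\phi_N=\sqrt{N\hbar}\,\phi$.

We first estimate the fluctuations of $A$. On $\F_N$, we have $A(w)=\sum_k\vartheta_kX_k$, where $\vartheta_k=\hbar^kN(N-1)\cdots(N-k+1)$. Here $X_k$ is the average, over ordered $k$-tuples of distinct particles, of a $k$-particle operator of norm at most $y^{-k}$. Disjoint tuples are uncorrelated in a product state, and at most a fraction $k^2/N$ of the pairs of tuples overlap. Hence
\[
\big\|(X_k-\ip{\phi^{\otimes N}}{X_k\phi^{\otimes N}})\phi^{\otimes N}\big\|\le ky^{-k}N^{-1/2}.
\]
Also $|\vartheta_k-(N\hbar)^k|\le2^kk(k-1)/N$. Summing over $k$, we get
\[
|\mathbb E(A(w)-a(w;\phi_N))|+\mathbb E|A(w)-a(w;\phi_N)|^2\le\frac C{Ny^2}.
\]
By Taylor's formula, the same bound holds for $\log A(w)-\log a(w;\phi_N)$. Shifting $w$ by $ic/2$ changes $p$ by $O(N^{-1}y^{-2})$. So \eqref{eq:QG} gives
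\begin{equation}\label{eq:fluct}
|\mathbb EZ|\le\frac{C_G}{NK},\qquad\mathbb E|Z|^2\le\frac{C_G}N,\qquad\text{where }Z=\hbar\,Q[G^K]-I_{G^K}(\phi_N).
\end{equation}

Next we bound the largest rapidity. Let $f(\lambda)=1-e^{-\lambda^2}$ and $G=1-f^q\in\mathcal G$. Lemma \ref{lem:asym} gives $I_{G^K}(\phi_N)=N\hbar+O(K^{-2q})$. By \eqref{eq:fluct},
\[
\mathbb E\sum_jf(\lambda_j/K)^q\le C(NK^{-2q}+K^{-1}).
\]
Suppose that $|\Im\lambda|\le1$ and $\xi=\Re\lambda$ satisfies $|\xi|\ge1$. Since $te^{-t}\le1-e^{-t}$,
\[
|f(\lambda/K)-f(\xi/K)|\le C|\xi|K^{-2}e^{-\xi^2/K^2}\le C|\xi|^{-1}f(\xi/K).
\]
So $\Re f(\lambda/K)^q\ge\frac12f(\xi/K)^q$ when $|\xi|$ exceeds a constant depending on $q$. For smaller $|\xi|$, we have $f(\lambda/K)^q=O(K^{-2q})$. Markov's inequality now gives, for large $K$,
\[
\mathbb P\big(\max_j|\Re\lambda_j|\ge K\big)\le C_{q,\phi}(NK^{-2q}+K^{-1}).
\]
As $q$ is arbitrary, for each $\delta>0$ the event $\max_j|\lambda_j|\le N^\delta$ has probability tending to one.

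Finally, take $G=\lambda^{n-1}e^{-\lambda^2}$ and $K=N^{1/(2n)}$. By \eqref{eq:In} and \eqref{eq:fluct}, $K^{n-1}\hbar\,Q[G^K]\to I_n(\phi)$ in mean square. On the above event, with $\delta$ small, this quantity differs from $\hbar Q_n$ by $O(N^{(n+1)\delta}K^{-2})=o(1)$. Hence $Q_n/N\to I_n(\phi)$ in probability.
\end{proof}

\end{document}
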